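\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=7em]{geometry}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\SL}{\mathrm{SL}_2(\ZZ)}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ov}{\overline}

\title{Taylor Coefficients of Hecke Eigenforms at CM Points}
\author{Claude}
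\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\noindent
\textbf{Abstract:}
We prove the analogue of Lehmer's conjecture at the elliptic fixed points of~$\SL$, for all cuspidal Hecke eigenforms of level~$1$: a Taylor coefficient at $i$ or at $e^{2\pi i/3}$ vanishes only if the stabilizer of the point forces it to. The same holds at every CM point in whose field one of $2$, $3$, $5$ splits, and at every CM point outside a sparse set of fields that does not depend on the eigenform. We also determine the vanishing of the central value in six families of Rankin--Selberg $L$-functions, in which the eigenform, the infinity type and the conductor all vary. The proofs rest on congruences with derivatives of Eisenstein series. As a corollary, we find all elliptic Poincar\'e series at the elliptic fixed points that vanish identically.
\\[.4em]
\textbf{Lehmer's conjecture $\cdot$ elliptic Poincar\'e series $\cdot$ central $L$-values}
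\\
\textbf{MSC Primary: 11F11 $\cdot$ MSC Secondary: 11F33, 11F67}
}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Lehmer asked in 1947 whether a Fourier coefficient of the discriminant function~$\Delta$ can be zero. A modular form also has a natural expansion at each point $z = x + iy$ of the upper half plane. If $f$ has weight~$k$, it reads
\begin{equation}
\label{eq:taylor}
  (1-X)^{-k}\, f\Big( \frac{z - \ov z X}{1 - X} \Big)
  = \sum_{n \ge 0} \partial^n f(z)\, \frac{(-4 \pi y X)^n}{n!},
  \qquad |X| < 1,
\end{equation}
where $\partial$ is the Maass--Shimura derivative. We call $\partial^n f(z)$ the $n$-th Taylor coefficient of~$f$ at~$z$. O'Sullivan and Risager~\cite{OR} proposed the analogue of Lehmer's conjecture for these coefficients at CM points. They proved it for $f = \Delta$ at CM points of small discriminant.

We study the same question for all eigenforms at once. Throughout, \emph{eigenform} means a normalized cuspidal Hecke eigenform for~$\SL$, unless we say otherwise. There is one obvious source of zeros. Let $s(z) \in \{2,4,6\}$ be the order of the stabilizer of~$z$ in~$\SL$. Since $\partial^n f$ has weight $k + 2n$, it vanishes at~$z$ whenever $s(z)$ does not divide $k + 2n$. This happens only in the orbits of $i$ and $\rho = e^{2 \pi i/3}$.

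\begin{maintheorem}
\label{thm:main}
Let $z$ be a CM point of discriminant~$D$. Assume that one of the primes $2$, $3$, $5$ splits in $\QQ(z)$, or that $D = -3 \cdot 7^{2m}$ for some $m \ge 0$. Then for every eigenform~$f$ of any weight~$k$ and every $n \ge 0$, we have
\[
  \partial^n f(z) \ne 0
  \quad\Longleftrightarrow\quad
  s(z) \mid k + 2n .
\]
In particular, $\partial^n f(i) \ne 0$ if and only if\/ $4 \mid k + 2n$, and $\partial^n f(\rho) \ne 0$ if and only if\/ $6 \mid k + 2n$.
\end{maintheorem}

\begin{remark}
(1) The discriminant~$D$ need not be fundamental. The fields in which $2$, $3$ or~$5$ splits have density $109/144$ among all imaginary quadratic fields.

(2) The theorem settles the question at both elliptic fixed points, but not at all CM points. For example, we do not decide it for $D = -27$ or $D = -163$. Theorem~\ref{thm:sparse} is the best that we can prove about the remaining points.
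\end{remark}

\subsection*{Central values}

Let $K$ be an imaginary quadratic field. A unitary Hecke character~$\chi$ of~$K$ is called anticyclotomic if it is trivial on~$\AAA_\QQ^\times$. Then $\chi_\infty(x) = (x/|x|)^{-w}$ for an even integer~$w$, which we call the weight of~$\chi$. Write $L(s, f \times \chi)$ for the Rankin--Selberg $L$-function of $f$ and~$\chi$, with center $s = 1/2$. It has degree~$4$ over~$\QQ$. As $f$ has level~$1$, its root number is $-1$ if $|w| < k$, and $+1$ if $|w| \ge k$.

\begin{maintheorem}
\label{thm:central}
Let $K$ have discriminant~$d$, and let $(d, p)$ be one of the pairs
\[
  (-3, 7),\quad (-4, 5),\quad (-7, 2),\quad (-8, 3),\quad (-11, 3),\quad (-19, 7).
\]
For every eigenform~$f$ and every anticyclotomic character~$\chi$ of~$K$ that is unramified outside~$p$, the value $L(1/2, f \times \chi)$ is nonzero if and only if the root number is~$+1$.
\end{maintheorem}

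\subsection*{The remaining CM points}

Call a CM point \emph{exceptional} if some Taylor coefficient of some eigenform vanishes there. The notion involves neither a weight nor an order of differentiation.

\begin{maintheorem}
\label{thm:sparse}
Each imaginary quadratic field contains only finitely many $\SL$-orbits of exceptional points. The number of fields of discriminant $|d| \le X$ that contain an exceptional point is $O\big((\log X)^{11}\big)$. Under the Riemann hypothesis for quadratic Dirichlet $L$-functions, there are only finitely many exceptional orbits in total.
\end{maintheorem}

\subsection*{Relation to earlier work}

The closest earlier work is~\cite{OR}. There the Taylor coefficients of~$\Delta$ are computed by a recursion, which is periodic modulo a suitable prime. Congruences among the Taylor coefficients of a fixed form were studied further by Datskovsky and Guerzhoy~\cite{DG} and by Larson and Smith~\cite{LS}. The idea to evaluate an Eisenstein congruence at ordinary CM points is also the basis of Kriz's work~\cite{Kr} on $p$-adic Rankin--Selberg $L$-functions. Our argument belongs to this circle of ideas. What it adds is uniformity in the eigenform, and a treatment of the points at which the congruence alone gives no information.

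Nonvanishing theorems for anticyclotomic twists, such as those of Hsieh~\cite{Hs}, apply to far more general $f$ and~$K$ than Theorem~\ref{thm:central}. They fix the form and allow exceptional characters, whereas Theorem~\ref{thm:central} has no exceptions. In degree~$2$, the nonvanishing of $L(f, k/2)$ for all eigenforms of weight $k \equiv 0 \pmod 4$ was recently obtained by means of modular forms modulo~$2$ in~\cite{Pr}. We do not use that result.

\subsection*{Method of proof}

If $p$ splits in~$\QQ(z)$, then by a theorem of Katz $\partial^n f(z)$ is a nonzero multiple of a value of the $p$-adic modular form $\theta^n f$, where $\theta = q\, d/dq$. Modulo~$p$ there are only finitely many forms $\theta^n f$ as $f$ and~$n$ vary. For $p \le 7$ all of them are derivatives of Eisenstein series, and there are $1$, $1$, $4$ and~$9$ of them for $p = 2$, $3$, $5$ and~$7$. We write them as polynomials in $E_4$ and~$E_6$ and read off their zeros.

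For $p = 2$ and~$3$ there are no ordinary zeros. For $p = 5$ there are three. Two of them belong to fields in which $3$ or~$7$ splits, and we dispose of them by changing the prime. The third is the reduction of~$i$. There we show that the extra automorphisms of the elliptic curve account for all zeros in the residue disc. Twisting by a character of $p$-power conductor permutes our finite list of forms, and this yields Theorem~\ref{thm:central}. For Theorem~\ref{thm:sparse} we compare the number of zeros of $\theta^n f$ modulo~$p$ with the size of a genus of quadratic forms.

\section{Preliminaries}

\subsection{Taylor coefficients}

We write $E_c$ for the Eisenstein series of weight~$c$ with constant term~$1$, and $G_c$ for its multiple with first Fourier coefficient~$1$. Put $P = E_2$, $Q = E_4$ and $R = E_6$. Then $1728 \Delta = Q^3 - R^2$ and $j = Q^3/\Delta$. Ramanujan's equations are
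\begin{equation}
\label{eq:ramanujan}
  \theta P = \frac{P^2 - Q}{12}, \qquad
  \theta Q = \frac{PQ - R}{3}, \qquad
  \theta R = \frac{PR - Q^2}{2}, \qquad
  \theta \Delta = P \Delta .
\end{equation}
In weight~$k$, the Maass--Shimura derivative is $\partial = \theta - k/(4 \pi y)$. It satisfies~\eqref{eq:ramanujan} with $P$ replaced by $P^* = P - 3/(\pi y)$. Hence for an eigenform $f = \sum a(m) q^m$ of weight~$k$ there are polynomials $F_n$, homogeneous of weight $k + 2n$, such that
\begin{equation}
\label{eq:polynomial}
  \theta^n f = F_n(P, Q, R)
  \qquad\text{and}\qquad
  \partial^n f = F_n(P^*, Q, R).
\end{equation}
Their coefficients lie in the totally real field~$\QQ(f)$ generated by the~$a(m)$. For these facts and for~\eqref{eq:taylor} we refer to Section~5 of~\cite{Za}.

\subsection{$p$-adic modular forms}
\label{ssec:p-adic}

Fix a prime~$p$ and embeddings of $\ov\QQ$ into $\CC$ and~$\CC_p$. Let $\cO \subset \CC_p$ be the ring of integers of a sufficiently large finite extension of~$\QQ_p$, and let $\fm$ be its maximal ideal. All congruences between $q$-series are modulo~$\fm$.

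A trivialized elliptic curve over a $p$-adically complete $\cO$-algebra is an elliptic curve~$E$ together with an isomorphism $\varphi \colon \widehat E \to \widehat{\mathbb G}_m$ of formal groups. It carries the differential $\omega_\varphi = \varphi^*(dT/T)$. Over the ring of integers $\cO_{\CC_p}$ of~$\CC_p$, every elliptic curve with ordinary reduction has a trivialization. Katz's ring~$V$ consists of the functions of trivialized elliptic curves that commute with base change. A classical modular form~$g$ over~$\cO$ defines the element $(E, \varphi) \mapsto g(E, \omega_\varphi)$ of~$V$. We use the following facts from Chapters~V and~VIII of~\cite{Ka}.

\begin{itemize}
\item[(V1)]
The ring $V$ is flat over~$\cO$, and the $q$-expansion map is injective on $V/\fm V$. In particular, an element of $V[1/p]$ with integral $q$-expansion lies in~$V$.

\item[(V2)]
The series~$P$ is the $q$-expansion of an element of~$V$ of weight~$2$. If $\omega_\varphi = u \omega$, the value $P(E, \omega) = u^2 P(E, \varphi)$ is therefore independent of~$\varphi$.

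\item[(V3)]
Let $E$ be a CM elliptic curve over~$\ov\QQ$, and let $\omega$ be a differential over~$\ov\QQ$ with period lattice $2 \pi i\, \Omega (\ZZ + \ZZ z)$. Then $P^*(E, \omega) := \Omega^{-2} P^*(z)$ is algebraic, and its formation commutes with $\Gal(\ov\QQ/\QQ)$. If $E$ has good ordinary reduction, then $P^*(E, \omega) = P(E, \omega)$.
\end{itemize}
In (V3) the endomorphism ring of~$E$ may be any order. Indeed, $P^*(E,\omega)$ and $P(E,\omega)$ are the coordinates of two complements to the Hodge line in $H^1_{\mathrm{dR}}(E)$, the antiholomorphic line and the unit root line. Both are stable under the endomorphisms of~$E$, and there is only one such complement. An auxiliary level structure prime to~$p$ can be added everywhere without affecting our arguments.

By \eqref{eq:polynomial}, (V1) and (V2), the series $\theta^n f$ is an element of~$V$ of weight $k + 2n$. The weight of a nonzero homogeneous element of $V/\fm V$ is well defined modulo $p - 1$, because $\mu_{p-1} \subset \ZZ_p^\times$ acts on trivializations.

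\subsection{CM points}
\label{ssec:cm}

Let $z$ be a CM point of discriminant~$D$, and let $E_z$ be the corresponding elliptic curve. Assume that $p$ splits in $K = \QQ(z)$. Write $D = p^{2m} D'$ with $p \nmid D'$. By Deuring's theorems (Chapter~13 of~\cite{La}), $E_z$ has good ordinary reduction, and the endomorphism ring of the reduction has discriminant~$D'$. Reduction is equivariant for the surjection $\Pic(D) \to \Pic(D')$ of class groups. The group $\Pic(D')$ acts simply transitively on the ordinary $j$-invariants in~$\ov\FF_p$ of discriminant~$D'$.

Combining \eqref{eq:polynomial} and (V3), we obtain the following comparison.

\begin{proposition}[Katz]
\label{prop:comparison}
Assume that $p$ splits in $\QQ(z)$, and let $\varphi$ be a trivialization of~$E_z$ over~$\cO_{\CC_p}$. If $\omega_\varphi = u \omega$, with $\omega$ and $\Omega$ as in~\textup{(V3)}, then
\[
  \Omega^{-k-2n}\, \partial^n f(z) = u^{k+2n}\, (\theta^n f)(E_z, \varphi).
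\]
\end{proposition}

\section{Eigenforms Modulo Small Primes}

\subsection{Congruences with Eisenstein series}

We recall three classical results on an eigenform $f = \sum a(m) q^m$ of weight~$k$.

\begin{itemize}
\item[(C1)]
If $p \le 3$, then $a(p) \equiv 0$, and $a(\ell) \equiv 1 + \ell$ for all primes $\ell \ne p$. See \cite{Se73,Se75,Ha}.

\item[(C2)]
If $p \ge 5$ and $a(p) \not\equiv 0$, then $f$ is congruent to a modular form of weight at most $p + 1$. See Section~2.2 of~\cite{Se73}.

\item[(C3)]
If $p \ge 5$, there are an integer~$b$ and a form $g = \sum a_g(m) q^m$ of weight $c \le p + 1$ such that $k \equiv c + 2b \pmod{p-1}$ and $a(\ell) \equiv \ell^b a_g(\ell)$ for all primes $\ell \ne p$. The form~$g$ is either an eigenform, or $G_c$ with $c \ge 4$ and $c \ne p - 1$. This is due to Serre and Tate; see \cite{Jo} and Theorem~3.4 of~\cite{Ed}.
\end{itemize}
We were able to exclude $G_{p-1}$ from (C3), since its eigenvalues modulo~$p$ are a twist of those of~$G_{p+1}$.

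\begin{proposition}
\label{prop:congruences}
Let $f$ be an eigenform and $n \ge 0$.
\begin{itemize}
\item[(i)] If $p \le 3$, then $\theta^n f \equiv \Delta$.
\item[(ii)] If $p \ge 5$, then $\theta^n f$ is congruent to a modular form of weight at most $p(p+1)$.
\item[(iii)] If $p = 5$, then $\theta^n f \equiv \theta^b G_2$ for some $b \ge 1$. If $p = 7$, then $\theta^n f \equiv \theta^b G_2$ or $\theta^n f \equiv \theta^b G_4$ for some $b \ge 1$.
\end{itemize}
\end{proposition}

\begin{proof}
For $p \le 3$, the Hecke relations modulo~$p$ do not depend on the even weight~$k$. Thus (C1), applied to $f$ and to~$\Delta$, gives $f \equiv \Delta$. Since $P \equiv 1$, we have $\theta \Delta \equiv \Delta$.

Let $p \ge 5$. If $n = 0$ and $a(p) \not\equiv 0$, then (ii) follows from~(C2). This case does not occur for $p \le 7$, because a nonzero form of weight at most~$8$ modulo~$p$ has nonzero constant term. In all other cases, the coefficients of $\theta^n f$ at multiples of~$p$ vanish modulo~$\fm$. Then (C3) and the Hecke relations give $\theta^n f \equiv \theta^b g$ for some $1 \le b \le p - 1$. Modulo~$p$, the operator $\theta$ raises the weight by $p + 1$, which proves~(ii). For $p = 5$ the only possible~$g$ is $G_6 \equiv G_2$. For $p = 7$ the possibilities are $G_4$ and $G_8 \equiv G_2$.
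\end{proof}

\subsection{The derivatives of Eisenstein series modulo $5$ and $7$}

By (V1), congruences of $q$-series are identities in $V/\fm V$. For $p = 5$ we have $Q \equiv 1$ and $P \equiv R$. Hence~\eqref{eq:ramanujan} gives
\[
  R^2 \equiv 1 + 2 \Delta, \qquad
  j \equiv \Delta^{-1}, \qquad
  \theta R \equiv \Delta, \qquad
  \theta \Delta \equiv R \Delta .
\]
Starting from $\theta G_2 \equiv \theta R$, we find
\begin{equation}
\label{eq:table5}
\begin{aligned}
  \theta G_2 &\equiv \Delta, &\qquad
  \theta^2 G_2 &\equiv R \Delta, \\
  \theta^3 G_2 &\equiv \Delta (1 + 3 \Delta), &
  \theta^4 G_2 &\equiv R \Delta (1 + \Delta),
\end{aligned}
\end{equation}
and $\theta^5 G_2 \equiv \theta G_2$. For $p = 7$ we have $R \equiv 1$ and $P \equiv Q^2$, so that
\[
  Q^3 \equiv 1 - \Delta, \qquad
  j \equiv \Delta^{-1} - 1, \qquad
  \theta Q \equiv 2 \Delta, \qquad
  \theta \Delta \equiv Q^2 \Delta .
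\]
Starting from $\theta G_2 \equiv 2\, \theta (Q^2)$ and $\theta G_4 \equiv 4\, \theta Q$, we find
\begin{equation}
\label{eq:table7}
\begin{aligned}
  \theta G_2 &\equiv Q \Delta, &\qquad
  \theta G_4 &\equiv \Delta, \\
  \theta^2 G_2 &\equiv \Delta (1 + \Delta), &
  \theta^2 G_4 &\equiv Q^2 \Delta, \\
  \theta^3 G_2 &\equiv Q^2 \Delta (1 + 2 \Delta), &
  \theta^3 G_4 &\equiv Q \Delta (1 + 3 \Delta), \\
  \theta^4 G_2 &\equiv Q \Delta (1 + 4 \Delta^2), \\
  \theta^5 G_2 &\equiv \Delta (1 + \Delta + 5 \Delta^2 + 3 \Delta^3), \\
  \theta^6 G_2 &\equiv Q^2 \Delta (1 + 2 \Delta + \Delta^2 + 5 \Delta^3).
\end{aligned}
\end{equation}
One more differentiation gives $\theta^7 G_2 \equiv \theta G_2$ and $\theta^4 G_4 \equiv \theta G_4$.

Put $S = R$ if $p = 5$, and $S = Q$ if $p = 7$. Let $\kappa \in \{6, 4\}$ be the weight of~$S$. We have shown that in both cases
\begin{equation}
\label{eq:shape}
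  \theta^n f \equiv S^e\, \Delta\, h(\Delta),
  \qquad
  0 \le e < \tfrac{p-1}{2},
  \qquad
  \kappa e \equiv k + 2n \pmod{p - 1},
\end{equation}
where $h$ is one of the polynomials in \eqref{eq:table5} or~\eqref{eq:table7}. The last congruence comes from comparing weights. It shows that $e = 0$ if and only if $p - 1$ divides $k + 2n$.

\begin{proposition}
\label{prop:units}
Let $(E, \varphi)$ be a trivialized elliptic curve over~$\cO_{\CC_p}$, and let $\ov\jmath \in \ov\FF_p$ be the reduction of its $j$-invariant. Then $(\theta^n f)(E, \varphi)$ is a unit in each of the following cases:
\begin{itemize}
\item[(i)] $p \le 3$;
\item[(ii)] $p = 5$ and $\ov\jmath \notin \{2, 3, 4\}$;
\item[(iii)] $p = 7$, and either $\ov\jmath = 1$ or $\ov\jmath$ has degree greater than~$3$ over~$\FF_7$;
\item[(iv)] $(p, \ov\jmath) = (5, 3)$ or $(7, 0)$, and $p - 1$ divides $k + 2n$.
\end{itemize}
\end{proposition}

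\begin{proof}
The value $\Delta(E, \varphi)$ is a unit, which proves~(i). Let $\delta$ be its reduction.

For $p = 5$, the factors $R$, $1 + 3 \Delta$ and $1 + \Delta$ vanish exactly if $\delta = 2$, $3$ and~$4$, respectively. These values correspond to $\ov\jmath = 3$, $2$ and~$4$. This gives~(ii), and it shows that $h(\delta) \ne 0$ if $\ov\jmath = 3$.

For $p = 7$, the factor~$Q$ vanishes exactly if $\ov\jmath = 0$, that is, if $\delta = 1$. The six nonconstant polynomials~$h$ in~\eqref{eq:table7} have degree at most~$3$. List them in the order $\theta^2 G_2, \ldots, \theta^6 G_2, \theta^3 G_4$. At $\delta = 4$, which corresponds to $\ov\jmath = 1$, their values are $5, 2, 2, 4, 2, 6$. At $\delta = 1$ their values are $2, 3, 5, 3, 2, 4$. This gives~(iii), and it shows that $h(\delta) \ne 0$ if $\ov\jmath = 0$.

In case~(iv) we have $e = 0$, and we have just seen that $h(\delta) \ne 0$.
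\end{proof}

\subsection{The residue discs of the elliptic fixed points}

If $e > 0$, then $\theta^n f$ does vanish modulo~$\fm$ at the reduction of $i$ or~$\rho$. We show that this zero lifts to the elliptic fixed point and to no other point.

\begin{lemma}
\label{la:disc}
Let $(p, j_0)$ be $(5, 1728)$ or $(7, 0)$. Let $(E, \varphi)$ be a trivialized elliptic curve over~$\cO_{\CC_p}$ whose $j$-invariant is different from~$j_0$ but has the same reduction. Then $(\theta^n f)(E, \varphi) \ne 0$.
\end{lemma}

\begin{proof}
Let $W$ be the completed ring of integers of the maximal unramified extension of~$\cO[1/p]$. Put $(Q_0, R_0) = (1, t)$ if $p = 5$, and $(Q_0, R_0) = (t, 1)$ if $p = 7$. Over $W[[t]]$ consider
\[
  \cE \colon\; y^2 = 4 x^3 - \tfrac{1}{12} Q_0\, x + \tfrac{1}{216} R_0,
  \qquad \omega = dx/y .
\]
We have $Q(\cE, \omega) = Q_0$ and $R(\cE, \omega) = R_0$, so that $S(\cE, \omega) = t$. The curve~$\cE$ is ordinary, and $W[[t]]$ is a complete local ring with algebraically closed residue field. Hence $\cE$ has a trivialization~$\psi$. Write $\omega_\psi = u \omega$ and $w = k + 2n$, and put
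\[
  \Phi(t) = u^w\, (\theta^n f)(\cE, \psi) = F_n\big( P(\cE, \omega), Q_0, R_0 \big) \in W[[t]] .
\]
By~\eqref{eq:shape} and the proof of Proposition~\ref{prop:units}, the reduction of~$\Phi$ modulo~$\fm$ is $t^e$ times a unit.

For $\lambda \in \mu_{p-1}$, the pair $(\cE, \lambda \omega)$ is isomorphic to the pullback of $(\cE, \omega)$ under $t \mapsto \lambda^{-\kappa} t$. Therefore $\Phi(\lambda^{-\kappa} t) = \lambda^{-w} \Phi(t)$. Every exponent~$r$ that occurs in~$\Phi$ thus satisfies $\kappa r \equiv w \pmod{p-1}$. By~\eqref{eq:shape}, the least such $r \ge 0$ is~$e$. So $t^e$ divides~$\Phi$ in $W[[t]]$, and the quotient is a unit.

Finally, $E$ is the fiber of~$\cE$ at some $t_0$ with $|t_0| < 1$. Since $j(E) \ne j_0$, we have $t_0 \ne 0$, and hence $\Phi(t_0) \ne 0$.
\end{proof}

\subsection{Twists}
\label{ssec:twists}

Let $m \ge 1$, and fix a primitive $p^m$-th root of unity $\zeta \in \cO$. We recall how the substitution $q \mapsto \zeta^v q$ acts on~$V$. Given $(E, \varphi)$, put $E' = E / \varphi^{-1}(\mu_{p^m})$. The dual isogeny $E' \to E$ is \'etale, so that it induces a trivialization~$\varphi'$ of~$E'$. The Weil pairing identifies its kernel with $\ZZ/p^m$, and
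\begin{equation}
\label{eq:splitting}
  E'[p^m] = \mu_{p^m} \times \ZZ/p^m .
\end{equation}
For $v \in (\ZZ/p^m)^\times$, let $C_v$ be the \'etale subgroup generated by $(\zeta^v, 1)$. Let $\varphi_v$ be the trivialization of $E_v = E'/C_v$ induced by~$\varphi'$. If $E$ is the Tate curve with parameter~$q$, then $E'$ has parameter~$q^{p^m}$. For a suitable sign of the Weil pairing, $C_v$ is generated by $\zeta^v q$, and $E_v$ has parameter $\zeta^v q$.

\begin{lemma}
\label{la:twist}
Let $\xi$ be a primitive Dirichlet character modulo~$p^m$, with Gauss sum $\tau(\xi) = \sum_v \xi(v) \zeta^v$. Choose $1 \le b \le p - 1$ such that $\xi(r)^{-1} \equiv r^b$ for all $r$ prime to~$p$. Then
\[
  (E, \varphi) \longmapsto \tau(\xi)^{-1} \sum_{v} \xi(v)\, (\theta^n f)(E_v, \varphi_v)
\]
is an element of~$V$, and it is congruent to $\theta^{n+b} f$.
\end{lemma}

\begin{proof}
The function lies in $V[1/p]$. Since $\xi$ is primitive, its $q$-expansion is
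\[
  \sum_{p \nmid r} \xi(r)^{-1} r^n a(r)\, q^r .
\]
This series is integral and congruent to $\theta^{n+b} f$. Now apply~(V1).
\end{proof}

\section{Nonvanishing at CM Points}

\subsection{Proof of Theorem~\ref{thm:main}}

We assume that $s(z)$ divides $k + 2n$ and have to show that $\partial^n f(z) \ne 0$. By Proposition~\ref{prop:comparison}, it suffices to find a prime~$p$ that splits in $K = \QQ(z)$ and for which $(\theta^n f)(E_z, \varphi) \ne 0$. Write $\ov\jmath$ for the reduction of~$j(z)$ at the prime under consideration.

\subsubsection*{The primes $2$ and $3$}

If one of them splits, Proposition~\ref{prop:units}\,(i) applies.

\subsubsection*{The discriminants $-4 \cdot 5^{2m}$ and $-3 \cdot 7^{2m}$}

Take $p = 5$ and $p = 7$, respectively. By Section~\ref{ssec:cm}, the reduction of~$E_z$ has $D' = -4$ or $D' = -3$. So $\ov\jmath$ is the reduction of $j_0 = 1728$ or $j_0 = 0$. If $m = 0$, then $s(z) = p - 1$, and Proposition~\ref{prop:units}\,(iv) applies. If $m > 0$, then $j(z) \ne j_0$, and Lemma~\ref{la:disc} applies.

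\subsubsection*{The prime $5$}

Assume that $5$ splits in~$K$. By Proposition~\ref{prop:units}\,(ii), we may assume that $\ov\jmath \in \{2, 3, 4\}$. These are the reductions of the singular moduli $-32768$, $1728$ and $-884736$, which have discriminants $-11$, $-4$ and~$-19$. The prime~$5$ splits in all three fields. By Section~\ref{ssec:cm}, we therefore have $D = 5^{2m} D'$ with $D' \in \{-11, -4, -19\}$. The first case has been treated, because $3$ splits in $\QQ(\sqrt{-11})$. So has the second.

It remains to consider $D = -19 \cdot 5^{2m}$. The prime~$7$ splits in $\QQ(\sqrt{-19})$, and we now take $p = 7$. We verify the hypothesis of Proposition~\ref{prop:units}\,(iii). If $m = 0$, then $j(z) = -884736 \equiv 1 \pmod 7$. Let $m \ge 1$, and suppose that $\ov\jmath \in \FF_{7^r}$ with $r \le 3$. The Frobenius of a model over~$\FF_{7^r}$ is an element of norm~$7^r$ in the order of discriminant~$D$. It is not a rational integer, since the curve is ordinary. Hence
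\[
  4 \cdot 7^r = t^2 + |D|\, v^2
\]
for integers $t$ and $v \ne 0$. The left hand side is $28$, $196$ or $1372$, and $|D| \ge 475$. This forces $r = 3$, $|D| = 475$, $v^2 = 1$ and $t^2 = 897$, which is impossible. \qed

\subsection{Proof of Theorem~\ref{thm:central}}

If the root number is~$-1$, the central value vanishes. In the other case we may replace $\chi$ by its inverse, which does not change the $L$-function. So we assume that $\chi$ has weight $w = k + 2n$ with $n \ge 0$. In all six cases, $K$ has class number~$1$ and $p$ splits in~$K$. Let $\fp$ be the prime of~$K$ determined by the embedding into~$\CC_p$. Identify $\cO_K \otimes \ZZ_p$ with $\ZZ_p \times \ZZ_p$, the first factor belonging to~$\fp$. On units we have $\chi(a, a') = \xi(a/a')$ for a character $\xi$ of~$\ZZ_p^\times$. Let $p^m$ be the conductor of~$\xi$.

\subsubsection*{Reduction to a finite sum}

View $\partial^n f$ as a function~$F$ of lattices $\Lambda \subset \CC$, homogeneous of degree~$-w$. Fix a lattice $\Lambda_1 \subset \CC$ with multiplier ring $\ZZ + p^m \cO_K$. An idele~$t$ of~$K$ sends it to the lattice $t \Lambda_1 = t_\infty^{-1} (t_{\mathrm{fin}} \Lambda_1)$. The function
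\[
  t \longmapsto \mathrm{covol}(t \Lambda_1)^{w/2}\, F(t \Lambda_1)
\]
is the restriction to a torus $\AAA_K^\times \subset \mathrm{GL}_2(\AAA_\QQ)$ of a vector in the automorphic representation generated by~$f$. By Waldspurger's theorem~\cite{Wa}, we have $L(1/2, f \times \chi) \ne 0$ as soon as the integral of this function against~$\chi$ over $\AAA_\QQ^\times K^\times \backslash \AAA_K^\times$ is nonzero. Since $K$ has class number~$1$, the integral is a nonzero multiple of
\begin{equation}
\label{eq:period}
  \sum_{v \in (\ZZ/p^m)^\times} \xi(v)\, F(\Lambda_v),
  \qquad \Lambda_v = (v, 1)\, \Lambda_1 .
\end{equation}
Triviality of~$\chi$ on the units of~$K$ means that
\begin{equation}
\label{eq:units}
  \xi(\epsilon)^2 = \epsilon^w
  \qquad \text{for all } \epsilon \in \cO_K^\times \subset \cO_{K, \fp}^\times = \ZZ_p^\times .
\end{equation}
If $m = 0$, then \eqref{eq:units} says that the order of $\cO_K^\times$ divides~$w$. The sum~\eqref{eq:period} then consists of a single term, which is nonzero by Theorem~\ref{thm:main}.

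\subsubsection*{Evaluation of the sum}

Let $m \ge 1$. Let $(E, \varphi)$ be a trivialized curve over $\cO_{\CC_p}$ with complex multiplication by~$\cO_K$, and apply the construction of Section~\ref{ssec:twists}. The curve $E' = E/E[\fp^m]$ again has complex multiplication by~$\cO_K$. The two factors in~\eqref{eq:splitting} are $E'[\fp^m]$ and $E'[\ov\fp^m]$, so that $(v, 1)\, C_1 = C_v$. Write $E'(\CC) = \CC/\Lambda$, and choose $\Lambda_1$ such that $\Lambda_1/\Lambda = C_1$. Then $E_v(\CC) = \CC/\Lambda_v$.

All the differentials $\omega_{\varphi_v}$ pull back to the same differential~$\omega_{\varphi'}$ on~$E'$. The constants $\Omega$ and $u$ in Proposition~\ref{prop:comparison} therefore contribute a factor that is independent of~$v$. Hence \eqref{eq:period} vanishes if and only if the function in Lemma~\ref{la:twist} vanishes at $(E, \varphi)$. That function is congruent to $\theta^{n+b} f$, and it suffices to show that $(\theta^{n+b} f)(E, \varphi)$ is a unit.

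For $p \le 3$ this is Proposition~\ref{prop:units}\,(i). For $(d, p) = (-19, 7)$ it is part~(iii), since $\ov\jmath = 1$. For $(d, p) = (-4, 5)$ and $(-3, 7)$, reduction modulo~$\fp$ is a bijection $\cO_K^\times \to \FF_p^\times$. As $\xi(\epsilon) \equiv \epsilon^{-b}$, equation~\eqref{eq:units} shows that $p - 1$ divides $w + 2b = k + 2(n + b)$. So part~(iv) applies. \qed

\subsection{Proof of Theorem~\ref{thm:sparse}}

Write $h_\square(D)$ for the number of squares in $\Pic(D)$. Siegel's theorem and genus theory give $h_\square(D) \gg_\varepsilon |D|^{1/2 - \varepsilon}$.

\begin{proposition}
\label{prop:genus}
Let $z$ be an exceptional point of discriminant~$D$, and let $p \ge 5$ split in $K = \QQ(z)$. Write $D = p^{2m} D'$ with $p \nmid D'$. Then $h_\square(D') \le p^2$.
\end{proposition}

\begin{proof}
Suppose that $\partial^n f(z) = 0$. Let $L$ be the Galois closure of~$\QQ(f)$, and let $H$ be the ring class field of discriminant~$D$. By \eqref{eq:polynomial} and~(V3), $\partial^n f$ also vanishes at all conjugates of~$E_z$ over~$KL$.

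Since $L$ is totally real, complex conjugation is central in $\Gal(KL/\QQ)$. On the other hand, it acts on $\Gal(H/K) = \Pic(D)$ by inversion. Hence $\Gal(H \cap KL / K)$ is killed by~$2$. The conjugates of~$E_z$ over~$KL$ thus contain an orbit under the squares in~$\Pic(D)$. By Section~\ref{ssec:cm}, their reductions have at least $h_\square(D')$ distinct $j$-invariants.

By Proposition~\ref{prop:comparison}, the reduction of $\theta^n f$ vanishes at all of them. It is nonzero, since its first Fourier coefficient is~$1$. By Proposition~\ref{prop:congruences}\,(ii), it is a modular form of weight at most $p(p+1)$. Such a form vanishes at no more than $p(p+1)/12 + 2 \le p^2$ values of~$j$.
\end{proof}

Fix $K$, and apply Proposition~\ref{prop:genus} to two different split primes $p_1, p_2 \ge 5$. It bounds the prime-to-$p_1$ part and the prime-to-$p_2$ part of the discriminant of an exceptional point. This bounds the discriminant itself and proves the first assertion.

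Now let $K$ contain an exceptional point, and let its discriminant~$d$ satisfy $X/2 < |d| \le X$. We have $h_\square(D') \ge h_\square(d)$ for every order of~$K$. If $X$ is large, Proposition~\ref{prop:genus} and Theorem~\ref{thm:main} therefore show that no prime $p \le X^{1/5}$ splits in~$K$. Under the Riemann hypothesis for the quadratic character~$\chi_d$, there is a split prime of size $O((\log |d|)^2)$. So $d$ is bounded, and the last assertion follows from the first.

For the second assertion we use an argument of Linnik. Let $\mathcal N$ be the set of products of ten distinct primes $p \le X^{1/5}$. Its elements are at most~$X^2$, and $|\mathcal N| \gg X^2 (\log X)^{-10}$. Only $O(\log X)$ primes divide~$d$, so at least half of the elements of~$\mathcal N$ are coprime to~$d$ if $X$ is large. On these elements $\chi_d$ takes the value $(-1)^{10} = 1$. The large sieve inequality (Chapter~7 of~\cite{IK}) gives
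\[
  \sum_{|d| \le X} \Big| \sum_{r \in \mathcal N} \chi_d(r) \Big|^2 \le 2 X^2\, |\mathcal N| .
\]
Hence there are at most $8 X^2/|\mathcal N| \ll (\log X)^{10}$ such fields with $X/2 < |d| \le X$. We conclude by summing over dyadic intervals. \qed

\subsection{Example: Weight $24$}

The two eigenforms of weight~$24$ are
\[
  f_\pm = \Delta (Q^3 + c_\pm \Delta) = \Delta^2 (j + c_\pm),
  \qquad c_\pm = -156 \pm 12 \sqrt{144169} .
\]
Modulo a prime above~$5$, the numbers $c_\pm$ reduce to $0$ and~$3$. So the two forms reduce to $\theta G_2$ and $\theta^3 G_2$ in~\eqref{eq:table5}. Modulo a prime above~$7$, the numbers $c_\pm$ reduce to $1$ and~$2$, and the forms reduce to $\theta G_4$ and $\theta^2 G_2$ in~\eqref{eq:table7}. The values of $f_\pm/\Delta^2$ at $i$ and~$\rho$ have norms
\[
  (1728 + c_+)(1728 + c_-) = -2^9 \cdot 3^6 \cdot 7^2
  \qquad\text{and}\qquad
  c_+ c_- = -2^{11} \cdot 3^4 \cdot 5^3 .
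\]
The first is prime to~$5$ and the second is prime to~$7$, in agreement with Proposition~\ref{prop:units}\,(iv).

\subsection{Elliptic Poincar\'e series}

Lehmer's conjecture is equivalent to the statement that no parabolic Poincar\'e series of weight~$12$ and positive index vanishes identically. The elliptic counterpart of these series, introduced by Petersson, is
\[
  \Psi_{k,n,z}(\tau)
  = \sum_{\gamma \in \SL} \frac{(\tau - z)^n}{(\tau - \ov z)^{n+k}} \,\Big|_k\, \gamma
  \qquad (k \ge 4 \text{ even},\; n \ge 0).
\]
It belongs to the space $\mathrm{S}_k$ of cusp forms of weight~$k$. For $f \in \mathrm{S}_k$, the Petersson product $\langle f, \Psi_{k,n,z} \rangle$ equals $\partial^n f(z)$ times a nonzero constant that does not depend on~$f$; see~\cite{IO}.

\begin{corollary}
Let $z$ be as in Theorem~\ref{thm:main}, for example $z = i$ or $z = \rho$. Then $\Psi_{k,n,z}$ vanishes identically if and only if\/ $\mathrm{S}_k = \{0\}$ or $s(z) \nmid k + 2n$. In all other cases its images under the Hecke operators span~$\mathrm{S}_k$.
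\end{corollary}

\begin{proof}
If $s(z) \nmid k + 2n$, then $\Psi_{k,n,z}$ is orthogonal to all of~$\mathrm{S}_k$. Otherwise, Theorem~\ref{thm:main} shows that its component along every eigenform is nonzero. The eigenforms are a basis of~$\mathrm{S}_k$, and they have distinct systems of eigenvalues.
\end{proof}

\begin{thebibliography}{Se75}
\small

\bibitem[DG]{DG}
B.~Datskovsky and P.~Guerzhoy, \emph{$p$-adic interpolation of Taylor coefficients of modular forms}, Math. Ann. 340 (2008).

\bibitem[Ed]{Ed}
B.~Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. 109 (1992).

\bibitem[Ha]{Ha}
K.~Hatada, \emph{Eigenvalues of Hecke operators on $\mathrm{SL}(2, \ZZ)$}, Math. Ann. 239 (1979).

\bibitem[Hs]{Hs}
M.-L.~Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. 19 (2014).

\bibitem[IO]{IO}
\"O.~Imamo\u{g}lu and C.~O'Sullivan, \emph{Parabolic, hyperbolic and elliptic Poincar\'e series}, Acta Arith. 139 (2009).

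\bibitem[IK]{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[Jo]{Jo}
N.~Jochnowitz, \emph{Congruences between systems of eigenvalues of modular forms}, Trans. Amer. Math. Soc. 270 (1982).

\bibitem[Ka]{Ka}
N.~M.~Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976).

\bibitem[Kr]{Kr}
D.~Kriz, \emph{Generalized Heegner cycles at Eisenstein primes and the Katz $p$-adic $L$-function}, Algebra Number Theory 10 (2016).

\bibitem[La]{La}
S.~Lang, \emph{Elliptic functions}, second edition, Springer, 1987.

\bibitem[LS]{LS}
H.~Larson and G.~Smith, \emph{Congruence properties of Taylor coefficients of modular forms}, Int. J. Number Theory 10 (2014).

\bibitem[OR]{OR}
C.~O'Sullivan and M.~S.~Risager, \emph{Non-vanishing of Taylor coefficients and Poincar\'e series}, Ramanujan J. 30 (2013).

\bibitem[Pr]{Pr}
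\emph{Proportion of Hecke eigenforms with nonzero central $L$-values II}, preprint, arXiv:2612.44072.

\bibitem[Se73]{Se73}
J.-P.~Serre, \emph{Formes modulaires et fonctions z\^eta $p$-adiques}, Modular functions of one variable III, Lecture Notes in Math. 350, Springer, 1973.

\bibitem[Se75]{Se75}
J.-P.~Serre, \emph{Valeurs propres des op\'erateurs de Hecke modulo $\ell$}, Ast\'erisque 24--25 (1975).

\bibitem[Wa]{Wa}
J.-L.~Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).

\bibitem[Za]{Za}
D.~Zagier, \emph{Elliptic modular forms and their applications}, The 1-2-3 of modular forms, Springer, 2008.

\end{thebibliography}

\end{document}
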